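# The Ernst–Brito conjecture for hard spheres: all restitution coefficients in high dimension, and uniform rates near the elastic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mischler and Mouhot proved that the homogeneous cooling state of inelastic hard spheres is unique and attracting when the restitution coefficient $\alpha$ is close to $1$. Their threshold for attraction depends on the initial datum. We remove the smallness assumption in all sufficiently large dimensions: for every $\alpha\in[0,1)$ the cooling state is unique and attracts every finite-energy solution. In every dimension $d\ge3$, we also prove attraction for $\alpha$ above a datum-independent threshold, with a rate that does not degenerate as $\alpha\to1$.

## 1. Setting and results

### 1.1 The equation

Let $d\ge3$, $\alpha\in[0,1)$, $\beta=\frac{1+\alpha}2$ and $\varepsilon=\frac{1-\alpha}2$. For $u=v-v_*$, $\hat u=u/|u|$ and $\sigma\in\mathbb S^{d-1}$, the post-collisional velocities are
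$$v'=v+z,\qquad v_*'=v_*-z,\qquad z=\tfrac\beta2(|u|\sigma-u).$$
We study $\partial_tf=Q(f,f)$, where
$$\langle Q(\mu_*,\mu),\phi\rangle=\iiint|u|\,b(\hat u\cdot\sigma)\,\big(\phi(v')-\phi(v)\big)\,d\sigma\,\mu(dv)\,\mu_*(dv_*).$$
The gain part is denoted by $Q^+$ and the symmetrised bilinear form by $\widetilde Q$. We consider two kinds of kernel.

* **(HS)** True hard spheres: $b(x)=\mathrm{const}\,(1-x)^{-(d-3)/2}$. Equivalently, the collision rate is $|u\cdot n|\,dn$ in the impact direction $n$.
* **(B)** $b$ is nondecreasing and lies between two positive constants. This includes all kernels of [MM2], and (HS) when $d=3$.

We fix the unit of time by multiplying $b$ by a constant so that $\beta\int\frac{1-\hat u\cdot\sigma}2\,b\,d\sigma=1$. Write $\|\mu\|_k=\int(1+|v|^k)\,d|\mu|$ and $\|\mu\|_{TV}=\int d|\mu|$. Let $W_2$ be the quadratic Wasserstein distance, and $\mathsf D_a\mu$ the image of $\mu$ under $v\mapsto av$.

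A *solution* is a weakly continuous weak solution $(f_t)_{t\ge0}$ made of centred probability measures, with $f_0\ne\delta_0$. We require that $\mathcal E(t)=\int|v|^2df_t$ be finite and continuous, and that all moments be locally bounded for $t>0$. Every centred finite-energy datum $f_0\ne\delta_0$ generates such a solution (see §2). Set
$$s=\int_0^t\mathcal E^{1/2},\qquad g_s=\mathsf D_{\mathcal E(t)^{-1/2}}f_t .$$
The *normalised solution* $g$ has unit energy and satisfies
$$\partial_sg=Q(g,g)-\zeta(g)\,\nabla\!\cdot(vg),\qquad \zeta(g)=\frac\varepsilon2\iint|u|^3\,dg\,dg_* .\tag{1}$$
A *profile* is a stationary normalised solution $G$. The self-similar solutions, or homogeneous cooling states, are the time translates of $F_t=\mathsf D_{1/(\zeta(G)t)}G$.

### 1.2 Previous results

The Ernst–Brito conjecture [EB], in its hard-sphere form, says that the profile is unique and attracts all solutions.

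* For inelastic Maxwell molecules, whose collision rate is constant, the conjecture was proved in [BCT]; see also [BC].
* For hard spheres with bounded, Lipschitz, convex, nondecreasing and positive $b$, profiles exist for $0<\alpha<1$ [MM1]. Mischler and Mouhot [MM2] proved uniqueness for $\alpha$ near $1$. They proved attraction of $L^1_3$ data when $1-\alpha$ is small in terms of the datum. Their decay exponent in $t$ is at most about $1$. For smooth data they obtain a further term in the expansion, with remainder exponent below $2$.
* Haff's law $\mathcal E(t)\asymp t^{-2}$ is known for $L^p$ data [MM1], and for finite-energy data under an explicit weak-inelasticity condition [AL].
* To my knowledge, the only uniqueness theorem for strong inelasticity and a nonconstant collision rate is [ABCLT]. It concerns a one-dimensional model with rate $|u|^\gamma$ and small $\gamma>0$.

### 1.3 New results

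**Theorem 1.** There is an absolute constant $d_0$ such that, for the kernel (HS), every $d\ge d_0$ and **every** $\alpha\in[0,1)$, the following hold.

1. There is exactly one profile $G_\alpha$. It is a radial density, and $\zeta(G_\alpha)=\frac{1-\alpha}{\sqrt2}\big(1+O(d^{-1/2})\big)$.
2. Every normalised solution satisfies, for $s\ge1$,
$$W_2(g_s,G_\alpha)\le C\,d^{1/60}\,\mathrm e^{-s/400},\qquad \|g_s-G_\alpha\|_4\le C_{d,\alpha}\,\mathrm e^{-s/400}.$$
The constant $C$ is absolute, and $C_{d,\alpha}$ does not depend on the solution.

**Theorem 2.** Let $d\ge3$ and let $b$ satisfy (B). There are $\alpha_*<1$ and $C,\lambda>0$, depending only on $d$ and $b$, such that for $\alpha\in[\alpha_*,1)$ there is exactly one profile $G_\alpha$, and every normalised solution satisfies
$$\|g_s-G_\alpha\|_6\le C\mathrm e^{-\lambda s}\qquad(s\ge1).$$

**Corollary 3.** In either setting, put $\zeta_\alpha=\zeta(G_\alpha)$, and take $\lambda=1/400$ in Theorem 1. Every solution satisfies $t^2\mathcal E(t)\to\zeta_\alpha^{-2}$. There is also $t_0\in\mathbb R$ such that
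$$\|f_t-F_{t+t_0}\|_{TV}=O(t^{-q})\qquad\text{for every }q<\lambda/\zeta_\alpha .$$
Moreover $\lambda/\zeta_\alpha\ge c/(1-\alpha)$, with $c>0$ independent of $\alpha$.

Theorem 1 is the main result. Its proof uses neither entropy nor perturbation from the elastic equation. We show that $\iint|u|^3dg\,dg_*$ is a Lyapunov functional up to an error $O(d^{-1/2})$, and then construct a contracting transport cost.

Theorem 2 strengthens the attraction statement of [MM2] in its own setting for $d\ge3$. After a time translation, the decay exponent tends to infinity in the elastic limit.

The conjecture for $d=3$ and arbitrary $\alpha$ is not settled here. The constant $d_0$ is computable from the proof but very large. The constant $C_{d,\alpha}$ and the constants of Theorem 2 are obtained by compactness.

## 2. Moments

In §§2–4, the constants $C,C_k$ are independent of $d$, $b$, $\alpha$ and the solution.

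Write $\sigma=(1-2c^2)\hat u-2c\sqrt{1-c^2}\,\omega$, where $c\in[0,1]$ and $\omega$ is a unit vector in $u^\perp$. Then $b\,d\sigma$ is the product of a finite measure $\nu(dc)$ and the uniform probability in $\omega$. Put
$$\Lambda=\nu([0,1]),\quad e=|v|^2,\quad r=\sqrt{1+e},\quad w=|u|^2,\quad y=e-e_*,\quad H=y+\varepsilon w .$$
We have $\beta\int c^2d\nu=1$, $2v\cdot u=w+y$ and $v\cdot\omega=v_*\cdot\omega$. Hence
$$z=-\beta\big(c^2u+c\sqrt{1-c^2}\,|u|\omega\big),\qquad
\Delta:=|v'|^2-e=-\beta\big(c^2H+2c\sqrt{1-c^2}\,|u|\,v\cdot\omega\big).\tag{2}$$
Also $\mathbb E_\omega(a\cdot\omega)^2\le|a|^2/(d-1)$ for every vector $a$.

Let $\kappa=\int c^4d\nu/\int c^2d\nu$. For (HS), $\kappa=4/(d+3)$. For constant $b$, $\kappa=(d+1)/(2d)$, and by Chebyshev's association inequality a nondecreasing $b$ gives no larger value. Thus $\kappa\le2/3$ in all our cases.

**Lemma 4.** Let $\gamma=4\varepsilon+\frac16$. For even $k\ge4$,
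$$|u|\!\int\!\mathbb E_\omega\big[|v'|^k+|v_*'|^k-|v|^k-|v_*|^k\big]d\nu\le-\gamma\big(|v|^{k+1}+|v_*|^{k+1}\big)+C_k\big(|v|^k|v_*|+|v||v_*|^k\big).\tag{3}$$
Every normalised solution is defined for all $s\ge0$ and satisfies $m_k(s):=\int|v|^kdg_s\le C_k$ for $s\ge1$.

*Proof.* By symmetry and homogeneity, assume $|v_*|\le|v|=1$. We have
$$|v'|^2=e-\beta c^2(y+\varepsilon w)+N,\qquad |v_*'|^2=e_*+\beta c^2(y-\varepsilon w)-N,$$
where $N$ is odd in $\omega$ and $|N|\le4c|v_*|$. Expand the powers. Every term that survives in the average in (3) contains a factor $c^2$. Since $y,w=1+O(|v_*|)$, this average differs by at most $C_kc^2|v_*|$ from its value at $v_*=0$, which is
$$\big(1-\beta(1+\varepsilon)c^2\big)^{k/2}+(\beta^2c^2)^{k/2}-1 .$$
This is largest for $k=4$, where its integral is
$$-2(1+\varepsilon)+2\beta\kappa(1+\varepsilon^2)=-4\varepsilon-2\beta\big(1-\kappa(1+\varepsilon^2)\big)\le-\gamma .$$
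As $|u|=1+O(|v_*|)$, (3) follows.

Now (1) and (3) give $m_k'\le-\gamma m_{k+1}+(C_k+k\zeta)m_k$. We have $\zeta\le\varepsilon(m_3+3)$ and $m_3m_4\le m_2m_5=m_5$. Therefore
$$m_4'\le-\tfrac16m_5+Cm_4 .$$
Since $m_{k+1}\ge m_k^{1+1/k}$, both $m_4$ and $\zeta$ are bounded away from $s=0$, by an absolute constant for $s\ge\frac12$. The bounds on the other moments for $s\ge1$ follow in the same way.

Finally, $\frac d{ds}\log\mathcal E=-2\zeta$. If $s(t)$ stayed bounded as $t\to\infty$, then $\mathcal E$ would stay bounded below, contradicting the definition of $s$. ∎

The use of scale-invariant moments follows [AL].

We recall why the usual Cauchy theory [MMR] applies to our class of solutions. For data with all moments, replace the rate $|u|$ by $\min(|u|,n)$, solve by Picard iteration, and take a weak limit using (3). General data are then approximated, and (3) produces all moments at positive times. The energy identity gives $\int_0^T\|f_t\|_3\,dt<\infty$. Uniqueness among all weak solutions with this property follows from the classical estimate
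$$\tfrac d{dt}\|f-\tilde f\|_2\le C\Lambda\,\|f+\tilde f\|_3\,\|f-\tilde f\|_2 .$$
Duhamel's formula shows that $\mathcal E(t)>0$. For $t>0$, both $f_t$ and $Q(f_t,f_t)$ are locally Lipschitz in time in every $\|\cdot\|_k$.

## 3. Concentration in high dimension

In §§3–4 the kernel is (HS). Put $m=(d-1)/2$. Then $\nu((c,1])=\Lambda(1-c^2)^m$ and $\Lambda=(d+1)/(2\beta)$. In particular $\int c^jd\nu\le C_jd^{1-j/2}$, and (2) gives
$$\int\mathbb E_\omega|\Delta|^q\,d\nu\le Cd^{1-q}(|v|+|v_*|)^{2q}\qquad(1\le q\le2).\tag{4}$$
For fixed $q\in(1,2]$ we use the dimension-free inequality
$$|a+a'|^q\le|a|^q+q|a|^{q-2}a\cdot a'+C|a'|^q .\tag{5}$$

**Proposition 5.** Let $\eta=d^{-1/64}$ and $s_d=1+3\log d$. If $s\ge s_d$ and $V,V_*$ are independent with law $g_s$, then
$$0\le\mathbb E|V-V_*|^3-2^{3/2}\le Cd^{-1/2},\qquad \big\||V|^2-1\big\|_{L^4}+\sup_{|a|=1}\|a\cdot V\|_{L^4}\le C\eta .\tag{6}$$

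*Proof.* Take independent $V_1,V_2,V_3$ with law $g_s$, where $s\ge1$. Put $u_{ij}=V_i-V_j$, $w_{ij}=|u_{ij}|^2$ and $D=\mathbb E|u_{12}|^3$.

When particle 1 collides with particle 3, the increment of $w_{12}$ is $\Delta$ evaluated at $(v,v_*)=(u_{12},u_{32})$. By (2), by (4) and (5) with $q=3/2$, and by Lemma 4,
$$D'\le-3\,\mathbb E\big[|u_{12}||u_{13}|(w_{12}-w_{23}+\varepsilon w_{13})\big]+\tfrac32\varepsilon D^2+Cd^{-1/2}.$$
Split
$$w_{12}-w_{23}+\varepsilon w_{13}=\beta(w_{12}-w_{23})+2\varepsilon\,u_{12}\cdot u_{13}.$$

The second part is the friction term of the granular media equation [BCP]. Let $\Phi(v)=\mathbb E[|v-V_2|(v-V_2)]$. Then $\mathbb E[V_1\cdot\Phi(V_1)]=D/2$, so by Cauchy–Schwarz
$$\mathbb E\big[|u_{12}||u_{13}|\,u_{12}\cdot u_{13}\big]=\mathbb E|\Phi(V_1)|^2\ge D^2/4 .$$
This part therefore absorbs $\frac32\varepsilon D^2$. Exchanging the indices 1 and 3 in the first part gives
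$$D'\le-\tfrac32\beta I+Cd^{-1/2},\qquad I=\mathbb E\big[|u_{13}|\,(|u_{12}|+|u_{23}|)\,(|u_{12}|-|u_{23}|)^2\big].$$

Let $a_1\ge a_2\ge a_3$ be the side lengths of the triangle $V_1V_2V_3$. The triangle inequality gives $a_1+a_3\le3a_2$. One of the three cyclic permutations of the nonnegative integrand of $I$ equals
$$a_2(a_1+a_3)(a_1-a_3)^2\ge\tfrac13(a_1^2-a_3^2)^2\ge\tfrac13(w_{12}-w_{23})^2 .$$
Hence $I\ge\frac19\mathbb E(w_{12}-w_{23})^2$. With $\Sigma=\mathbb E[V\otimes V]$, direct expansion gives
$$\mathbb E(w_{12}-w_{23})^2=2\operatorname{Var}|V|^2+8\operatorname{tr}\Sigma^2\ \ge\ 2\operatorname{Var}|V|^2+4\operatorname{tr}\Sigma^2=\operatorname{Var}w_{12}.\tag{7}$$
Since $\mathbb Ew_{12}=2$, we have $8\le D^2\le2\,\mathbb Ew_{12}^2$. Thus $\operatorname{Var}w_{12}\ge(D^2-8)/2\ge2(D-2^{3/2})$. Using $\beta\ge\frac12$, we obtain
$$D'\le-\tfrac16(D-2^{3/2})+Cd^{-1/2}.$$
As $D(1)\le C$, the first assertion follows.

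Next, $\mathbb Ew_{12}=2$ gives
$$D-2^{3/2}=\mathbb E\big[(|u_{12}|-\sqrt2)^2(|u_{12}|+2^{-1/2})\big].$$
By Cauchy–Schwarz and Lemma 4, $\operatorname{Var}w_{12}\le Cd^{-1/4}$. By (7), the variables $|V|^2-1$ and $a\cdot V$, for $|a|=1$, have $L^2$ norm at most $Cd^{-1/16}$. Conclude with $\|F\|_{L^4}^4\le\|F\|_{L^2}\|F\|_{L^6}^3$. ∎

## 4. A contracting transport cost

Fix
$$p=\tfrac{99}{50},\qquad p'=\tfrac p{p-1}\in(2,3),\qquad \theta=d^{1-p/2}=d^{1/100}.$$
Then $\theta\eta\to0$ as $d\to\infty$, and $d^{1-p}\le\eta^p$. Let $\chi(e)=\frac12(1-e)_+^2$ and define
$$\rho_1=|v-\tilde v|^p,\qquad \rho_2=\Omega\,|e-\tilde e|^p,\qquad \Omega=1+\chi(e)+\chi(\tilde e)\in[1,2].$$
Let $\mathcal W$ be the optimal transport cost for $\rho=\rho_1+K\rho_2$.

**Proposition 6.** For $d\ge d_0$ there is $K\in(0,C\theta^p]$ such that any two normalised solutions with the same $\alpha$ satisfy
$$\mathcal W(g_s,\tilde g_s)\le\mathrm e^{-(s-s_d)/100}\,\mathcal W(g_{s_d},\tilde g_{s_d})\qquad(s\ge s_d).$$

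We use Tanaka's coupling [T] in the parallel form of [R], and couple the deflection angles as in [FG, FM]. Weighting a cost by a Lyapunov function is familiar from Harris-type theorems [HMS].

### Step 1. The coupling

Fix $s\ge s_d$. Let $(V,\tilde V)$ be an optimal coupling of $g_s,\tilde g_s$, and $(V_*,\tilde V_*)$ an independent copy. Write $\mathbb E_*$ for expectation over the latter, and $\delta F=F-\tilde F$ for any quantity $F$.

Let $c(x)=(1-x^{1/m})_+^{1/2}$. For $\xi>0$, define $z,\Delta$ by (2) with $c=c(\xi/|u|)$, and $\tilde z,\tilde\Delta$ with $\tilde c=c(\xi/|\tilde u|)$. There is no jump when $\xi\ge|u|$. On $(0,|u|)$, the image of $\Lambda\,d\xi$ is $|u|\,\nu(dc)$.

Let $\tilde\omega$ be the image of $\omega$ under a plane rotation taking $\hat u$ to $\hat{\tilde u}$, with measurable choices in degenerate cases. It is uniform on the unit sphere of $\tilde u^\perp$. The rotation moves only one coordinate of $\omega$, so $\mathbb E_\omega|\delta\omega|^2=|\delta\hat u|^2/(d-1)$. Consequently
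$$|\tilde u|\,\|\delta\omega\|_{L^2(\omega)}\le Cd^{-1/2}|\delta u| .\tag{8}$$

Put $\mathcal I[F]=\Lambda\int_0^\infty\mathbb E_\omega F\,d\xi$. Then $\mathcal I[z]=-|u|u$ and $\mathcal I[\Delta]=-|u|H$. Define
$$\mathcal G\rho=\mathbb E\Big[\mathcal I\big[\rho(V+z,\tilde V+\tilde z)-\rho(V,\tilde V)\big]+\zeta V\cdot\nabla_v\rho+\tilde\zeta\,\tilde V\cdot\nabla_{\tilde v}\rho\Big].$$
We claim that the upper right derivative satisfies
$$\tfrac{d^+}{ds}\mathcal W(g_s,\tilde g_s)\le\mathcal G\rho .\tag{9}$$

Indeed, by the time regularity noted in §2, $g_{s+\tau}=\mathsf D_{a}\mu$, where $a=1+\zeta\tau+O(\tau^2)$ and $\mu=g_s+\tau Q(g_s,g_s)+O(\tau^2)$ in total variation. The same holds with tildes. Take $\xi$ uniform on $(0,1/(\Lambda\tau))$. The laws of $V+z$ and $\tilde V+\tilde z$ are then within $O(\tau^2)$ of $\mu$ and $\tilde\mu$.

Modify these variables on an event of probability $O(\tau^2)$ so that their laws are exactly $\mu,\tilde\mu$, and multiply them by $a,\tilde a$. By Hölder's inequality and the moment bounds, the modification changes the expected cost by $o(\tau)$. By dominated convergence, the resulting coupling has cost $\mathbb E\rho+\tau\mathcal G\rho+o(\tau)$. This proves (9).

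### Step 2. Consequences of concentration

Set
$$X=|\delta V|,\quad Y=|\delta e|,\quad R=r+\tilde r\ge2,\quad U=|u|+|\tilde u|,\qquad \mathcal X^p=\mathbb E[RX^p],\quad\mathcal Y^p=\mathbb E[RY^p].$$
The normalisation gives $\mathbb E\,\delta V=0$ and $\mathbb E\,\delta e=0$. Also $|R-R_*|\le U\le R+R_*\le RR_*$ and $U\,\delta|u|=\delta w$. From
$$\delta w=\delta e+\delta e_*-2\,\delta(V\cdot V_*),\qquad \delta(V\cdot V_*)=\delta V\cdot V_*+\tilde V\cdot\delta V_*,\tag{10}$$
independence and (6) give
$$\|\delta w\|_{L^p}\le C(\mathcal Y+\eta\mathcal X).\tag{11}$$

We have $\big||u|-r\big|\le(|e_*-1|+2|V\cdot V_*|)/r$. Hence, for every value of $(V,\tilde V)$, the quantity
$$\Xi=\big||u|-r\big|+\big||\tilde u|-\tilde r\big|+|e_*-1|+|\tilde e_*-1|$$
satisfies
$$\big(\mathbb E_*(R_*\Xi)^3\big)^{1/3}\le C\eta .\tag{12}$$

Since $\mathbb E\,\delta w=0$, we may write $\delta\zeta=\frac\varepsilon2\mathbb E\,\delta\big(w^{3/2}-\frac32\sqrt2\,w\big)$. The function in parentheses has derivative $\frac32(\sqrt w-\sqrt2)$. Thus (6), (12) and Hölder's inequality give
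$$|\zeta-\sqrt2\,\varepsilon|\le C\eta,\qquad|\delta\zeta|\le C\eta\|\delta w\|_{L^p}\le C\eta(\mathcal Y+\eta\mathcal X).\tag{13}$$

### Step 3. The difference of the jumps

We prove
$$\mathbb E\,\mathcal I\big[|\delta z|^p\big]\le C\theta\,\mathcal X^{p-1}(\mathcal Y+\eta\mathcal X),\qquad \mathbb E\,\mathcal I\big[|\delta\Delta|^p\big]\le Cd^{1-p}(\mathcal X^p+\mathcal Y^p).\tag{14}$$

Let $A_1(x)=c(x)^2$ and $A_2(x)=c(x)\sqrt{1-c(x)^2}$. Both vanish for $x\ge1$. At $x=\mathrm e^{-t}<1$ we have $c^2=1-\mathrm e^{-t/m}$, and
$$A_1\le\frac tm,\quad|xA_1'|\le\frac1m,\quad A_2\le\sqrt{\frac tm},\quad|xA_2'|\le\frac1{2m\sqrt{\mathrm e^{t/m}-1}}\le\frac1{2\sqrt{mt}} .$$
Put $N_i=\|A_i\|_{L^p}+\|xA_i'\|_{L^p}$. Then $N_1\le C/d$ and $N_2\le C/\sqrt d$. The second bound is the reason for taking $p<2$.

Differentiating $A_i(\xi/a)$ in $a$ and using Minkowski's inequality gives
$$\|A_i(\cdot/a)-A_i(\cdot/\tilde a)\|_{L^p}\le pN_i\,|a^{1/p}-\tilde a^{1/p}| .$$
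Hence, for quantities $T,\tilde T$ independent of $\xi$,
$$\big\|\delta\big(A_i(\xi/|u|)\,T\big)\big\|_{L^p(d\xi)}\le CN_i\,U^{1/p}\,[T],\qquad[T]:=|\delta T|+\frac{\big|\delta|u|\big|}U\,|T| .\tag{15}$$
Here and below, $0/0=0$.

For $z$, we have $[u]\le2|\delta u|$ and $[\,|u|\omega\,]\le2\big|\delta|u|\big|+|\tilde u||\delta\omega|$. By (8) and (15),
$$\mathcal I\big[|\delta z|^p\big]\le Cd^{1-p}\,U|\delta u|^p+C\theta\,|\delta u|^{p-1}|\delta w| .$$
Since $\mathbb E[U|\delta u|^p]\le C\mathcal X^p$, (11) gives the first part of (14).

For $\Delta$, put $Z=Y+Y_*+R_*X+RX_*$. By (10), $|\delta w|+|\delta H|\le CZ$. Also $|H|\le2|u|(R+R_*)$, and
$$(R+R_*)\big|\delta|u|\big|\le\big(U+2\min(R,R_*)\big)\big|\delta|u|\big|\le|\delta w|+2Z .$$
So $[H]\le CZ$.

In $T=|u|\,V\cdot\omega$ and $\tilde T$, we may replace $(V,\tilde V)$ by $(V_*,\tilde V_*)$. We may therefore assume $R\le R_*$. Then
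$$\delta T=|u|\,\delta V\cdot\omega+(\delta|u|)\,\tilde V\cdot\omega+|\tilde u|\,\tilde V\cdot\delta\omega,$$
and (8) gives
$$\|[T]\|_{L^2(\omega)}\le Cd^{-1/2}(R_*X+R|\delta u|)\le Cd^{-1/2}Z .$$
By (15), $\mathcal I[|\delta\Delta|^p]\le Cd^{1-p}UZ^p$. Finally, $\mathbb E[UZ^p]\le C(\mathcal X^p+\mathcal Y^p)$ by $U\le RR_*$, independence and Lemma 4. This proves (14).

### Step 4. The cost $\rho_1$

Let $J(a)=|a|^{p-2}a$, and let $F=-\mathbb E_*[|u|u]+\zeta V$ be the drift of $V$. By (5),
$$\mathcal G\rho_1\le p\,\mathbb E[J(\delta V)\cdot\delta F]+C\,\mathbb E\,\mathcal I[|\delta z|^p].$$
Use the identities
$$\delta(|u|u)=\frac U2(\delta V-\delta V_*)+\frac{u+\tilde u}{2U}\,\delta w,\qquad \mathbb E_*[U\,\delta V_*]=\mathbb E_*[(U-R)\,\delta V_*].$$
Together with (12) and (13), they give
$$\big|\delta F+(\tfrac R2-\sqrt2\,\varepsilon)\,\delta V\big|\le C\eta(X+\mathcal X)+\mathbb E_*|\delta w|+R|\delta\zeta| .$$
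Since $R\ge2$ and $\varepsilon\le\frac12$, we have $\frac R2-\sqrt2\,\varepsilon\ge\frac R7$. By Hölder's inequality, (11), (13) and (14),
$$\mathcal G\rho_1\le-\tfrac17\mathcal X^p+C\theta\,\mathcal X^{p-1}(\mathcal Y+\eta\mathcal X).\tag{16}$$

### Step 5. The cost $\rho_2$

The drift of $e$ is $B=-\mathbb E_*[|u|H]+2\zeta e$. We compare it with
$$B_0(e)=-r(e-1)-\varepsilon r^3+2\sqrt2\,\varepsilon e .$$

**(a) Reduction to the drift.** If $e\ge0$ and $e+\Delta\ge0$, then
$$|\chi(e+\Delta)-\chi(e)|^2+|\chi(e+\Delta)-\chi(e)-\chi'(e)\Delta|\le C\Delta^2/r^4 .$$
This is clear for $e\le2$. For $e>2$, the left side is bounded and vanishes unless $|\Delta|\ge r^2/3$.

Let $\Gamma=\Delta^2/r^4+\tilde\Delta^2/\tilde r^4$, and let $\Omega^+,Y^+$ be the values after the jump. Since $p'>2$ and $|\Omega^+-\Omega|\le1$, Young's inequality gives
$$|\Omega^+-\Omega|\,\big|(Y^+)^p-Y^p\big|\le C|\Omega^+-\Omega|\big(Y^{p-1}|\delta\Delta|+|\delta\Delta|^p\big)\le C\big(\Gamma Y^p+|\delta\Delta|^p\big).$$
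By (4), $\mathbb E_*\mathcal I[\Gamma]\le CR/d$. Expanding the increment of $\Omega Y^p$ and using (5) and (14), we get
$$\mathcal G\rho_2\le\mathbb E\Big[p\,\Omega J(\delta e)\,\delta B+Y^p\big(\chi'(e)B+\chi'(\tilde e)\tilde B\big)\Big]+Cd^{1-p}(\mathcal X^p+\mathcal Y^p).\tag{17}$$

**(b) Replacing $B$ by $B_0$.** Where $\chi'(e)\ne0$ we have $e\le1$, and there $|B-B_0(e)|\le C\eta$ by (12) and (13).

For $\delta B$, use (10) to write
$$\delta(|u|H)=\big(P+\tfrac U2\big)\delta e+\big(P-\tfrac U2\big)\delta e_*-2P\,\delta(V\cdot V_*),\qquad P=\frac{y+\tilde y}{2U}+\varepsilon\Big(U-\frac{|u||\tilde u|}U\Big).$$
Let $P_0$ be obtained from $P$ by replacing $(|u|,|\tilde u|,y,\tilde y)$ with $(r,\tilde r,e-1,\tilde e-1)$. It does not depend on the starred variables, and
$$\delta B_0=\big(-P_0-\tfrac R2+2\sqrt2\,\varepsilon\big)\delta e .$$

We have $|y+\tilde y|\le U(R+R_*)$, so $|P|\le RR_*$. Moreover
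$$\frac{y+\tilde y}U-\frac{e+\tilde e-2}R=\frac{y+\tilde y}U\cdot\frac{R-U}R+\frac{2-e_*-\tilde e_*}R,$$
and $(a,\tilde a)\mapsto a+\tilde a-a\tilde a/(a+\tilde a)$ is Lipschitz on $[0,\infty)^2$. Hence $|P-P_0|+|U-R|\le CR_*\Xi$.

Because $\mathbb E_*\delta e_*=0$, we may subtract $P_0-\frac R2$ from the coefficient of $\delta e_*$. Then (6), (12) and (13) yield
$$|\delta B-\delta B_0|\le C\eta\,(Y+\mathcal Y+RX)+2R\,\mathbb E_*\big[R_*|\tilde V\cdot\delta V_*|\big]+2R^2|\delta\zeta| .$$
Multiply by $Y^{p-1}$ and take expectations. In the middle term, integrate the unstarred variables first, using $\|R\,\tilde V\cdot a\|_{L^p}\le C\eta|a|$. This gives
$$\mathbb E\big[Y^{p-1}|\delta B-\delta B_0|\big]\le C\eta\,\mathcal Y^{p-1}(\mathcal X+\mathcal Y).\tag{18}$$

**(c) The limiting drift contracts.** We have
$$B_0'(e)=-\tfrac32(1+\varepsilon)r+\tfrac1r+2\sqrt2\,\varepsilon .$$
Both $B_0'$ and $q:=B_0'+r/20$ are decreasing and convex functions of $e$. For $\varepsilon\le\frac12$, direct evaluation gives $q(0)\le\frac14$ and $q(1)\le-\frac12$.

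The function $B_0$ is concave, with $B_0(0)\ge\frac12$ and $B_0(1)=0$. Thus, on $[0,1]$,
$$2q(e)\le\tfrac12(1-e)-e\le\tfrac12(1-e)^2\le(1-e)B_0(e).$$
Since $q<0$ on $[1,\infty)$, it follows that $2q_++\chi'B_0\le0$ on $[0,\infty)$.

Convexity of $B_0'$ gives $\delta B_0/\delta e\le\frac12\big(B_0'(e)+B_0'(\tilde e)\big)$. As $1\le p\,\Omega\le4$, we conclude that
$$p\,\Omega\,\frac{\delta B_0}{\delta e}+(\chi'B_0)(e)+(\chi'B_0)(\tilde e)\le-\frac R{40}.$$
Combining this with (17) and (18),
$$\mathcal G\rho_2\le-\tfrac1{40}\mathcal Y^p+C\eta\,\mathcal Y^{p-1}(\mathcal X+\mathcal Y)+Cd^{1-p}(\mathcal X^p+\mathcal Y^p).\tag{19}$$

### Step 6. Conclusion

For large $d$, Young's inequality turns (16) and (19) into
$$\mathcal G\rho_1\le-\tfrac1{10}\mathcal X^p+C_1\theta^p\mathcal Y^p,\qquad\mathcal G\rho_2\le-\tfrac1{50}\mathcal Y^p+C_2\eta^p\mathcal X^p .$$
Take $K=100C_1\theta^p$. Since $\theta\eta\to0$, for $d\ge d_0$ we obtain
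$$\mathcal G\rho\le-\tfrac1{100}(\mathcal X^p+K\mathcal Y^p)\le-\tfrac1{100}\mathcal W(g_s,\tilde g_s),$$
where we used $R\ge2\ge\Omega$.

The function $s\mapsto\mathrm e^{s/100}\mathcal W(g_s,\tilde g_s)$ is lower semicontinuous. By (9), its upper right derivative is nonpositive at every $s\ge s_d$. It is therefore nonincreasing, which proves Proposition 6. ∎

## 5. Strong convergence and proof of Theorem 1

From now on, constants may depend on $d$ and $b$. The preliminary results of this section hold for both (HS) and (B).

We first recall the standard estimate for differences. Suppose $\partial_th=2\widetilde Q(\mu_t,h)$, where the $\mu_t$ are probability measures with bounded moments. Keep the sign of the loss term proportional to $h$, and take absolute values in the other terms. For even $k\ge4$, (3) gives
$$\frac d{dt}\|h\|_k\le\int\big(C(1+|v|^k)-\gamma|v|^{k+1}\big)\,d|h|\le-\|h\|_k+A\int_{|v|\le A}d|h| ,\tag{20}$$
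where $A$ depends on the moment bounds but not on $\alpha$.

We also use an elementary fact.

**(S)** Let $\Psi_n\to\Psi$ in $C^1_{loc}$ on an open subset of full measure of a manifold, on which $\Psi$ is a submersion into $\mathbb R^d$. If $\varrho_n\to\varrho$ in $L^1$, then $\Psi_\#\varrho$ has a density, and $(\Psi_n)_\#\varrho_n\to\Psi_\#\varrho$ in total variation.

To prove it, approximate $\varrho$ by a continuous function compactly supported in that set, localise, and change variables.

**Lemma 7.**

1. If $G$ is a probability density with finite energy, then $Q^+(G,\delta_v)$ and $Q^+(\delta_v,G)$ are continuous $L^1$-valued functions of $(\alpha,v)\in[0,1]\times\mathbb R^d$.
2. Let $g^n$ be normalised solutions with coefficients $\alpha_n$, and let $s_n\to\infty$. Then a subsequence of $g^n_{s_n}$ converges to a density in every $\|\cdot\|_k$.

*Proof.* (1) For $u\ne0$, the derivatives of $v'$ in $\sigma$ span $\sigma^\perp$. Also
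$$\nabla_{v_*}(\sigma\cdot v')=\tfrac\beta2(\sigma-\hat u),\qquad\nabla_v(\sigma\cdot v')=(1-\tfrac\beta2)\sigma+\tfrac\beta2\hat u$$
are nonzero almost everywhere. Apply (S) in the variables $(v_*,\sigma)$, respectively $(v,\sigma)$.

(2) We iterate the gain term, as in [MW]. By Lemma 4 and Hölder's inequality, for $s\ge1$ the loss rate satisfies
$$\ell_{g}(v):=\Lambda\!\int|v-v_*|\,dg_*\ge\frac\Lambda2\iint|u|\,dg\,dg_*\ge c\Lambda,$$
with $c>0$ absolute. Let $c_0>0$ be a lower bound for $c\Lambda$ independent of $\alpha$.

The propagator of $\partial_s+\zeta\nabla\cdot(v\,\cdot)+\ell_g$ has the form $S_{\tau,s}\mu=\mathsf D_a(\varphi\mu)$, with $0\le\varphi\le\mathrm e^{-c_0(s-\tau)}$. For $s-\tau\le T$, both $a\ge1$ and the Lipschitz constant of $\varphi$ are bounded in terms of $T$. For $s\ge T+1$, two applications of Duhamel's formula give
$$g_s=\iint_{s-T<\tau'<\tau<s}S_{\tau,s}\,Q^+\big(g_\tau,S_{\tau',\tau}Q^+(g_{\tau'},g_{\tau'})\big)\,d\tau'd\tau+O_{TV}(\mathrm e^{-c_0T/2}).$$
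For the remainder, we used $S_{s-T,\tau}g_{s-T}\le g_\tau$ and Cauchy–Schwarz, which give $\|S_{s-T,\tau}g_{s-T}\|_1\le C\mathrm e^{-c_0(\tau-s+T)/2}$.

The main term is a superposition, of total weight $T^2/2$, of the measures
$$\mathsf D_{a_2}\Big(\varphi_2\,Q^+\big(\delta_{v_3},\mathsf D_{a_1}(\varphi_1Q^+(\delta_{v_2},\delta_{v_1}))\big)\Big).$$
We claim that these are densities, depending continuously in $L^1$ on $(\alpha,v_i,a_i,\varphi_i)$. Here the $\varphi_i$ carry the topology of locally uniform convergence.

At $v_1=v_2$ this holds because the mass is $O(|v_1-v_2|)$. Otherwise, the velocity $x$ after the first collision and dilation ranges over a sphere of positive radius. The second collision produces
$$v''=x+\tfrac\beta2\big(|x-v_3|\sigma-(x-v_3)\big).$$
For $x\ne v_3$, its derivatives in $\sigma$ span $\sigma^\perp$. A nonzero tangent vector $\dot x$ gives
$$\sigma\cdot\dot v''=(1-\tfrac\beta2)\,\sigma\cdot\dot x+\tfrac\beta2\,\frac{x-v_3}{|x-v_3|}\cdot\dot x,$$
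which is nonzero for almost every $\sigma$. So (S) proves the claim.

Restricting the $v_i$ to a large ball causes a uniformly small error, by Lemma 4. The parameters then range over a compact set, and the closed convex hull of a compact subset of $L^1$ is compact. Hence, for each $\epsilon>0$, all but finitely many $g^n_{s_n}$ lie within $\epsilon$ of a compact subset of $L^1$. A subsequence therefore converges in total variation to a density. Lemma 4 upgrades this to every $\|\cdot\|_k$. ∎

**Proof of Theorem 1.** By Lemma 4, $\mathcal W(g_{s_d},\tilde g_{s_d})\le C\theta^p$. Proposition 6 gives $\mathcal W(g_s,\tilde g_s)\le Cd^{1/20}\mathrm e^{-s/100}$ for $s\ge s_d$. Since $\mathbb EX^2\le\|X\|_{L^p}\|X\|_{L^{p'}}$, we get
$$W_2(g_s,\tilde g_s)\le Cd^{1/60}\mathrm e^{-s/400}.\tag{21}$$
For $s\le s_d$ this holds too, because $W_2\le2$.

Taking $\tilde g_s=g_{s+\tau}$ shows that $g_s$ is Cauchy in $W_2$. Let $G$ be its limit. Integrate (1) over $[s,s+1]$ against a test function and let $s\to\infty$. By Lemma 4, $G$ is a profile.

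By (21), $G$ is the only profile and it attracts every normalised solution. Uniqueness implies that it is radial. Proposition 5 gives the expansion of $\zeta(G)$. By Lemma 7(2), $G$ is a density, and $h=g_s-G$ tends to $0$ in every $\|\cdot\|_k$, uniformly over all solutions.

It remains to obtain the rate in $\|\cdot\|_4$. We have
$$\partial_sh+\zeta(g)\nabla\!\cdot(vh)=\widetilde Q(g+G,h)-\big(\zeta(g)-\zeta(G)\big)\nabla\!\cdot(vG).$$
Here $\nabla\cdot(vG)=Q(G,G)/\zeta(G)$ has finite $\|\cdot\|_4$ norm, and $|\zeta(g)-\zeta(G)|\le CW_2(g,G)$. The drift only changes the constant $C$ in (20). Thus
$$\tfrac d{ds}\|h\|_4\le-\|h\|_4+A\|h\|_{TV}+C\mathrm e^{-s/400}.$$

Next write
$$\widetilde Q(g+G,h)=-\ell_gh+Q^+(h,h)+\int\mathsf k(v)\,h(dv),\qquad \mathsf k(v)=Q^+(G,\delta_v)+Q^+(\delta_v,G)-\ell_{\delta_v}G .$$
By Lemma 7(1), $\mathsf k:\mathbb R^d\to L^1$ is continuous, and it has linear growth. Given $\epsilon>0$, cutting off and mollifying in $v$ gives a Lipschitz map within $\epsilon(1+|v|^4)$ of $\mathsf k$. Therefore
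$$\Big\|\int\mathsf k\,dh\Big\|_{TV}\le\epsilon\|h\|_4+C_\epsilon W_2(g,G).$$
Enlarging $d_0$, we have $\ell_g\ge c\Lambda\ge1$. Hence, as $s\to\infty$,
$$\tfrac d{ds}\|h\|_{TV}\le-\|h\|_{TV}+(\epsilon+o(1))\|h\|_4+C_\epsilon\mathrm e^{-s/400}.$$
Choose $\epsilon=1/(8A)$. After a time independent of the solution, $\mathcal N=\|h\|_4+2A\|h\|_{TV}$ satisfies $\mathcal N'\le-\frac12\mathcal N+C\mathrm e^{-s/400}$. This completes the proof. ∎

## 6. Proof of Theorem 2

Assume (B). Let $M$ be the centred Maxwellian of unit mass and energy. Indicating $\alpha$ by a subscript, put $\mathcal Lh=2\widetilde Q_1(M,h)$. Let $\Pi$ be the projection onto $\operatorname{span}\{M,v_iM,|v|^2M\}$ that preserves mass, momentum and energy. We use two results on the elastic equation.

* **[LM]** Let $d\ge3$ and let $b$ lie between positive constants. Every conservative measure solution converges exponentially to its Maxwellian in $\|\cdot\|_2$, with constants depending only on the kernel and the conserved quantities. In particular, a conservative solution defined for all $t\in\mathbb R$, with positive temperature, is Maxwellian.
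* **[Mo]** For such $b$, $\mathcal L$ generates a semigroup on an $L^1$ space with a stretched exponential weight. In that space, $\|\mathrm e^{t\mathcal L}(1-\Pi)\|\le C\mathrm e^{-\lambda_0t}$ for some $\lambda_0\in(0,1)$.

The normalisation of the energy removes the slow mode of [MM2]. A similar device is used for ballistic annihilation in [ABL].

**Step 1. Polynomial weights.** We use the factorisation argument of [GMM]. By (20), $\mathrm e^{t\mathcal L}$ extends to the integrable functions with finite $\|\cdot\|_4$ norm. With $\mathcal A=A\mathbf 1_{|v|\le A}$ and $\mathcal B=\mathcal L-\mathcal A$, (20) also gives $\|\mathrm e^{t\mathcal B}h\|_4\le\mathrm e^{-t}\|h\|_4$. The operator $\mathcal A$ maps this space boundedly into the space of [Mo]. Applying $1-\Pi$ to
$$\mathrm e^{t\mathcal L}=\mathrm e^{t\mathcal B}+\int_0^t\mathrm e^{(t-\tau)\mathcal L}\mathcal A\,\mathrm e^{\tau\mathcal B}\,d\tau$$
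gives
$$\|\mathrm e^{t\mathcal L}(1-\Pi)h\|_4\le C\mathrm e^{-\lambda_0t}\|h\|_4,\qquad\|\mathrm e^{t\mathcal L}h\|_4\le C\|h\|_4 .\tag{22}$$

**Step 2. Uniform approach to $M$.** Write $o(1)$ for a quantity that tends to $0$ as $(\alpha,s)\to(1,\infty)$, uniformly over all solutions. We claim that
$$\|g_s-M\|_k=o(1)\qquad\text{for every }k.\tag{23}$$

Take $\alpha_n\to1$, $s_n\to\infty$ and normalised solutions $g^n$. By Lemma 4 and (1), a subsequence of $g^n_{s_n+\,\cdot}$ converges weakly, locally uniformly on $\mathbb R$, with bounded moments. Since $\zeta\le C\varepsilon\to0$, the limit is a conservative elastic solution defined on $\mathbb R$. By [LM] it equals $M$. Lemma 7(2) makes the convergence of $g^n_{s_n}$ strong, which proves (23).

**Step 3. Existence of a profile.** For the kernels of [MM2] this is proved in [MM1]. The same fixed-point argument covers (B).

Consider the centred probability measures of unit energy with $m_k\le C_k$ for all even $k\ge4$. For suitable $C_k$, this set is nonempty, convex and weakly compact. By the differential inequalities in Lemma 4, it is invariant under (1). The flow is weakly continuous on it, by uniqueness. The Schauder–Tychonoff theorem gives a fixed point of the time-$2^{-n}$ map for each $n$, and any limit point is a profile $G$.

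By Lemma 7(2), $G$ is a density. By (23), $\|G-M\|_k=o(1)$. Since $Q_1(M,M)=0$, Lemma 7(1) and the moment bounds give $\|Q_\alpha(G,G)\|_6=o(1)$. As $\zeta(G)\ge\sqrt2\,\varepsilon$, the profile equation yields, for $a\in[\frac12,2]$,
$$\|\mathsf D_aG-G\|_6\le C|a-1|\,\|\nabla\!\cdot(vG)\|_6\le o(1)\,\frac{|a-1|}\varepsilon .\tag{24}$$

**Step 4. Contraction.** First suppose that $g$ consists of densities. Fix $T>0$; the quantities $o(1)$ may now depend on $T$. Let $f,\bar f$ solve the original equation with $f_0=g_s$ and $\bar f_0=G$. Put $h=f-\bar f$, so that $\Pi h_0=0$.

On $[0,T]$ both energies are $1+O(\varepsilon T)$. By (23), $\|f_t-M\|_5+\|\bar f_t-M\|_5=o(1)$ there. Write
$$\partial_th=\mathcal Lh+\mathcal R,\qquad\mathcal R=\widetilde Q_\alpha(f+\bar f-2M,h)+2(\widetilde Q_\alpha-\widetilde Q_1)(M,h).$$
The norm $\|(\widetilde Q_\alpha-\widetilde Q_1)(M,\delta_v)\|_4$ is at most $C(1+|v|^5)$. By Lemma 7(1) and interpolation with higher moments, it tends to $0$ locally uniformly in $v$. Hence $\|\mathcal R\|_4\le o(1)\|h\|_6$.

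By (20), $\|h_t\|_6\le C_T\|h_0\|_6$ on $[0,T]$. Duhamel's formula and (22) then give
$$\|h_t\|_4\le\big(C\mathrm e^{-\lambda_0t}+o(1)\big)\|h_0\|_6 .$$
Inserting this into (20) with $k=6$, we find
$$\|h_T\|_6\le\big(C'\mathrm e^{-\lambda_0T}+o(1)\big)\|h_0\|_6,$$
where $C'$ is independent of $T$. Choose $T$ so that $C'\mathrm e^{-\lambda_0T}\le\frac14$.

Let $a,\bar a=1+o(1)$ be the inverse square roots of the energies of $f_T,\bar f_T$. Then $\mathsf D_{\bar a}\bar f_T=G$ and $\mathsf D_af_T=g_{s'}$, where $s'\in(s,s+T]$ depends continuously on $s$. The energy identity $\mathcal E'=-\varepsilon\iint|u|^3df\,df_*$ gives $|a/\bar a-1|\le C_T\,\varepsilon\|h_0\|_6$. By (24),
$$\|g_{s'}-G\|_6\le\|\mathsf D_ah_T\|_6+\|\mathsf D_{a/\bar a}G-G\|_6\le\big(\tfrac14+o(1)\big)\|g_s-G\|_6 .$$

Choose $\alpha_*$ and $s_1\ge1$ so that the last factor is at most $\frac12$ for $\alpha\ge\alpha_*$ and $s\ge s_1$. Every $s'\ge s_1+T$ arises from some $s\in[s'-T,s')$. Iterating backwards and using Lemma 4 proves the estimate, with $\lambda=(\log2)/T$.

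For a general solution, approximate $g_1$ by normalised densities with bounded moments. The corresponding solutions consist of densities [MMR], and they converge weakly to $g_{1+\,\cdot}$ by uniqueness. The estimate is uniform, so it passes to the limit by lower semicontinuity. Applying it to any other profile proves uniqueness. ∎

## 7. Proof of Corollary 3

Let $a=\mathcal E^{-1/2}$. Then
$$\frac{da}{dt}=\frac{d\log a}{ds}=\zeta(g_s)=\zeta_\alpha+O(\mathrm e^{-\lambda s}).$$
Thus $a\sim\zeta_\alpha t$ and $a\asymp\mathrm e^{\zeta_\alpha s}$, so $\mathrm e^{-\lambda s}=O(t^{-\lambda/\zeta_\alpha})$. Integrating $da/dt-\zeta_\alpha$ gives a number $t_0$ such that
$$a=\zeta_\alpha(t+t_0)\big(1+O(t^{-q})\big)\qquad\text{for all }q<\lambda/\zeta_\alpha .$$
One can take $t_0=0$ if $\lambda\le\zeta_\alpha$.

Dilations preserve total variation, and $\nabla\cdot(vG_\alpha)$ is a finite measure. Hence
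$$\|f_t-F_{t+t_0}\|_{TV}\le\|g_s-G_\alpha\|_{TV}+C\Big|\frac a{\zeta_\alpha(t+t_0)}-1\Big|=O(t^{-q}).$$
Finally, $\zeta_\alpha\le C(1-\alpha)$ by Lemma 4. ∎
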